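# The Huang–Yang formula for hard spheres, with a remainder of optimal order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Huang–Yang formula for the ground state energy density of the dilute spin-½ Fermi gas, as both an upper and a lower bound, for every nonnegative radial interaction of finite range. This includes hard spheres, for which the formula was predicted in 1957. The remainder is $O(\rho^{8/3})$, uniformly in the spin polarization. This order cannot be improved in such a uniform statement, and it is new even for smooth potentials.

## 1. The result

Let $v:\mathbb R^3\to[0,\infty]$ be measurable and radial, with $v(x)=0$ for $|x|>R$. Let $a\le R$ be its scattering length. For hard spheres, $v=\infty$ on $|x|\le R$ and $a=R$. On the torus of side $L$ and volume $V=L^3$, consider
$$H_v=-\sum_i\Delta_i+\sum_{i<j}v(z_i-z_j),$$
acting on functions that are antisymmetric in $N_\uparrow$ spin-up coordinates and, separately, in $N_\downarrow$ spin-down coordinates.

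Let $e(\rho_\uparrow,\rho_\downarrow)$ be the limit of the ground state energy per volume as $L\to\infty$ and $N_\sigma/V\to\rho_\sigma$. We use the standard facts [Ro, Ru] that at low density this limit exists, does not depend on boundary conditions, and is convex. Since $v\ge0$, it is nondecreasing in each $\rho_\sigma$.

Put $\rho=\rho_\uparrow+\rho_\downarrow$ and $\mu_\sigma=(6\pi^2\rho_\sigma)^{2/3}$. The Huang–Yang energy is
$$e_{\rm HY}=\tfrac35(6\pi^2)^{2/3}\big(\rho_\uparrow^{5/3}+\rho_\downarrow^{5/3}\big)+8\pi a\rho_\uparrow\rho_\downarrow+a^2\mathcal F,$$
where, with $k=\frac{r+r'}2+p$ and $k'=\frac{r+r'}2-p$,
$$\mathcal F=\frac1{8\pi^7}\int_{r^2\le\mu_\uparrow}\!dr\int_{r'^2\le\mu_\downarrow}\!dr'\int_{\mathbb R^3}dp\left(\frac1{2p^2}-\frac{\mathbf 1(k^2>\mu_\uparrow,\ k'^2>\mu_\downarrow)}{k^2+k'^2-r^2-r'^2}\right).\tag{1}$$
This is the integral evaluated in closed form in [GHNS1]. There, $p$ is shifted by $(r-r')/2$ in the second term. The shift does not change the value, because the integrals of $p^{-2}$ over a large ball and over a fixed translate of it differ by $o(1)$. For $\rho_\uparrow=\rho_\downarrow$,
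$$\mathcal F=\tfrac4{35}(11-2\log 2)(9\pi)^{2/3}\rho^{7/3},$$
as predicted for hard spheres by Huang and Yang [HY].

### Previous results

For the class of potentials above, the best bounds I know of on $e$ minus the first two terms of $e_{\rm HY}$ are:

- the lower bound $-Ca\rho^2(a^3\rho)^{1/39}$ of Lieb, Seiringer and Solovej [LSS];
- the upper bound $C_\epsilon a\rho^2(a^3\rho)^{1/3-\epsilon}$ of Lauritsen [La].

Neither reaches the order of $a^2\mathcal F$.

For $v\in L^2$, which excludes hard cores, Giacomelli, Hainzl, Nam and Seiringer proved
$$-C_v\,\rho^{7/3+1/120}\le e-e_{\rm HY}\le C_v\,\rho^{7/3+1/9}.$$
The upper bound is in [GHNS1]. The lower bound is in [GHNS2] and assumes comparable spin densities. These papers built on [FGHP, Gi].

Related recent work treats positive temperature [CWZ], the upper bound in two dimensions [HSS], and the Lee–Huang–Yang upper bound for hard-sphere bosons [BBCOS].

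### The new result

**Theorem 1.** There are universal constants $c,C>0$ such that, for every $v$ as above and all $\rho_\uparrow,\rho_\downarrow\ge0$ with $\rho R^3\le c$,
$$-C\,aR^2\rho^{8/3}\le e(\rho_\uparrow,\rho_\downarrow)-e_{\rm HY}\le C\,R^3\rho^{8/3}.$$
In particular, $e=e_{\rm HY}+O(a^3\rho^{8/3})$ for hard spheres.

Thus both halves of the Huang–Yang formula hold in the presence of a hard core. In addition, the exponents $1/120$ and $1/9$ both improve to $1/3$.

The exponent $8/3$ in Theorem 1 cannot be increased. Indeed, for $\rho_\downarrow=0$ and bounded $v\neq0$, the difference $e-e_{\rm HY}$ is asymptotic to a positive multiple of $\rho^{8/3}$ [LS1, LS2]. We do not determine the coefficient of $\rho^{8/3}$.

### Method

We write the energy as a constant plus three nonnegative terms, up to a two-sided error (Proposition 2). Completing the square with cubic corrections to the annihilation operators is an idea from [CHN, GHNS2]. The factorization of energy denominators by a Laplace transform is from [GHNS1]. We add three ingredients.

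1. We make the particle–hole transformation in slightly enlarged Fermi balls, and keep the whole pair field inside one square. The resulting estimates never involve $\int v$.
2. For the upper bound we use a non-unitary exponential, in the spirit of the coupled-cluster ansatz [CK]. The main square vanishes exactly on this state, and its norm never has to be computed.
3. We insert the hard core by randomly deleting close pairs of particles, a quantum version of Matérn's thinning [Ma]. Like a Jastrow factor (compare [HSS]), this replaces $v$ by a potential concentrated on a sphere. It preserves normalization exactly, so no cluster expansion is needed.

## 2. An approximate sum of squares

We may assume $a,\rho>0$. Rescale lengths so that $\max_\sigma\mu_\sigma=1$. Then $R$ is small, and the errors to be proved are $CaR^2$ and $CR^3$. Fix $\delta$ with
$$a\le R\le\delta\le\delta_0,$$
where $\delta_0\le1/6$ is a small universal constant.

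All constants $C$ and $O(\cdot)$ are universal. The side $L$ is large depending on the other parameters, but not on the wave function. In particular, $o(V)$ terms can be absorbed into $a\delta^2V$.

### 2.1. Potentials

Let $\ell=2R$. In Sections 2–4, $u$ is one of two measures:

- $u=v(\xi)\,d\xi$, where $v$ is bounded;
- $u=w$, where $w$ is $\frac{2a}{\ell(\ell-a)}$ times surface measure on $|\xi|=\ell$.

In either case there is a continuous radial function $0\le\omega\le1$ such that
$$m:=(1-\omega)u\ \text{ has mass }8\pi a,\qquad \omega=m*\frac1{8\pi|\cdot|}.$$
In the first case $1-\omega$ is the scattering solution [LY, Appendix A]. In the second case $\omega(\xi)=a/\max(|\xi|,\ell)$.

The Fourier transform $\hat m(p)=\int e^{-ip\xi}dm(\xi)$ is real and even. It satisfies $|\hat m|\le8\pi a$ and $|\hat m(p)-8\pi a|\le CaR^2p^2$. Define
$$\beta=\int\omega\,dm=\frac1{(2\pi)^3}\int\frac{\hat m(p)^2}{2p^2}\,dp\le8\pi a,\qquad\text{so that}\quad\int(1-\omega)^2du=8\pi a-\beta.\tag{2}$$
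The heat evolution $m_t=e^{2t\Delta}m$ on $\mathbb R^3$ satisfies
$$0\le m_t\le Cat^{-3/2},\qquad\int_0^\infty m_t\,dt=\omega.\tag{3}$$

Let $H_u^{\uparrow\downarrow}$ be the Hamiltonian in which only opposite spins interact, through $u$. Its quadratic form is continuous on $H^1$.

### 2.2. Particles and holes

Let $\psi_{\sigma,k}$, $k\in\frac{2\pi}L\mathbb Z^3$, be the annihilation operators, and let $\psi_\sigma(x)=V^{-1/2}\sum_ke^{ikx}\psi_{\sigma,k}$. Let $P_\sigma=\{k:k^2\le\mu_\sigma+\delta\}$, and let $\nu_\sigma V$ be the number of lattice points in $P_\sigma$. Then $\nu_\sigma=\rho_\sigma+O(\delta)$.

We define four species of fermions, which together satisfy the canonical anticommutation relations.

| $j$ | modes | $c_{j,k}$ | $\varepsilon_j(k)$ | $\lambda_j(k)$ |
|---|---|---|---|---|
| 1 | $k\notin P_\uparrow$ | $\psi_{\uparrow,k}$ | $k^2-\mu_\uparrow$ | $\varepsilon_1-\delta/2$ |
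| 2 | $k\notin P_\downarrow$ | $\psi_{\downarrow,k}$ | $k^2-\mu_\downarrow$ | $\varepsilon_2-\delta/2$ |
| 3 | $k\in P_\downarrow$ | $\psi^*_{\downarrow,-k}$ | $(\mu_\downarrow-k^2)_+$ | $\varepsilon_3+\delta/4$ |
| 4 | $k\in P_\uparrow$ | $\psi^*_{\uparrow,-k}$ | $(\mu_\uparrow-k^2)_+$ | $\varepsilon_4+\delta/4$ |

Sums over a momentum of species $j$ run over the modes in row $j$. Writing $\mu_j$ for the $\mu_\sigma$ in that row, we have
$$\varepsilon_j\le2\lambda_j,\qquad\lambda_j(k)\ge\tfrac14\max(\delta,|k^2-\mu_j|).\tag{4}$$

For $s\ge\delta$ and $L\ge1/\delta$, comparison with volume gives $\#\{k:|k^2-\mu_j|\le s\}\le CV(s+s^{3/2})$. Hence $\gamma_j(t):=V^{-1}\sum_ke^{-t\lambda_j(k)}$ satisfies
$$\gamma_1,\gamma_2\le C(t^{-1}+t^{-3/2}),\qquad\gamma_3,\gamma_4\le C(1+t)^{-1}.\tag{5}$$
The second bound also holds for $j=1,2$ if the sum is restricted to $|k|\le5$.

For a multiplier $g$, set $c_j[g](x)=V^{-1/2}\sum_kg(k)e^{ikx}c_{j,k}$. Its operator norm is
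$$\|g\|_2:=\Big(V^{-1}\sum_k|g(k)|^2\Big)^{1/2}.$$
Write $c_j(x)=c_j[1](x)$ and $c_j^t(x)=c_j[e^{-t\lambda_j}](x)$. Then $\|c_j^t(x)\|^2\le\gamma_j(t)$, and
$$\psi_\uparrow(x)=c_1(x)+c_4(x)^*,\qquad\psi_\downarrow(x)=c_2(x)+c_3(x)^*.$$
The fields $c_3,c_4$ and their first two derivatives have norm $O(1)$.

Define $D_t(z)=c_3^t(z)^*c_4^t(z)^*$ and $D=D_0$. Then
$$\|D_t(z)\|\le C(1+t)^{-1},\qquad\|D_t(z)-D(z)\|\le C\min(t,1).\tag{6}$$
Whenever $x,y,z,\xi$ occur together, $x=z+\xi/2$ and $y=z-\xi/2$.

### 2.3. The decomposition

For $\mathbf k=(k_1,\dots,k_4)$ with $\sum_j k_j=0$, put
$$p=\frac{k_1-k_2}2,\qquad E=\sum_j\varepsilon_j(k_j)=\frac\delta2+\sum_j\lambda_j(k_j),\qquad\phi(\mathbf k)=\frac{\hat m(p)}E.$$
The constraint $\sum_j k_j=0$ is understood in all sums over $\mathbf k$. Define
$$B=\frac1V\sum_{\mathbf k}\phi(\mathbf k)\,c_{1,k_1}^*c_{2,k_2}^*c_{3,k_3}^*c_{4,k_4}^*=\int_0^\infty\!dt\,e^{-\delta t/2}\!\int\! dm(\xi)\!\int\! dz\;c_1^t(x)^*c_2^t(y)^*D_t(z),\tag{7}$$
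and $T_{j,k}=[c_{j,k},B]$. Each $T_{j,k}$ is cubic in the operators $c^*$.

The operator $B$ preserves $N_\uparrow$ and $N_\downarrow$. Only finitely many $k_3,k_4$ occur in it, and $\sum_{\mathbf k}E\phi^2<\infty$ by (14) below. So $B$ is bounded on each particle-number sector and preserves $H^1$. The algebraic identities below can be checked with a cutoff on $k_1,k_2$, which this summability allows us to remove.

For a normalized $\Psi\in H^1$ with particle numbers $N_\sigma=n_\sigma V$, define the nonnegative quantities
$$\begin{aligned}
S_0&=\sum_\sigma\sum_{k\in P_\sigma}(k^2-\mu_\sigma)_+\|\psi_{\sigma,k}\Psi\|^2,\\
S_1&=\sum_{j,k}\varepsilon_j(k)\|(c_{j,k}+T_{j,k})\Psi\|^2,\\
S_2&=\int du(\xi)\int dz\,\big\|\big(\psi_\downarrow(y)\psi_\uparrow(x)-(1-\omega(\xi))D(z)\big)\Psi\big\|^2.
\end{aligned}$$
We also set
$$\mathcal N_j=\sum_k\|c_{j,k}\Psi\|^2,\qquad\mathcal N=\sum_j\mathcal N_j,\qquad\mathcal N_>=\sum_{j,k:\ \varepsilon_j(k)\ge\delta}\|c_{j,k}\Psi\|^2.$$

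**Proposition 2.** Suppose $|n_\sigma-\rho_\sigma|\le\delta$, and let
$$\mathcal E=e_{\rm HY}+\sum_\sigma\mu_\sigma(n_\sigma-\rho_\sigma)+8\pi a(n_\uparrow n_\downarrow-\rho_\uparrow\rho_\downarrow).$$
Then every such $\Psi$ satisfies
$$\mathcal N_>\le C\delta^{-1}S_1+Ca^2V,\tag{8}$$
$$\big|\langle\Psi,H_u^{\uparrow\downarrow}\Psi\rangle-\mathcal EV-S_0-S_1-S_2\big|\le C\frac a\delta S_1+Ca\delta^2V.\tag{9}$$

We will measure errors by $Y:=\mathcal N_>+\delta^2V$. There are at most $C\delta V$ modes with $\varepsilon_j<\delta$, and all of them have $j\in\{3,4\}$. Therefore
$$\mathcal N_1+\mathcal N_2\le\mathcal N_>,\qquad\mathcal N\le\mathcal N_>+C\delta V,\qquad a\mathcal N\le\delta\mathcal N\le CY.\tag{10}$$
Moreover, for $t\ge0$,
$$\int\|c_3^t(z)c_4^t(z)\Psi\|^2dz\le CY.\tag{11}$$
To see this, split both fields into the parts with $\varepsilon_j<\delta$ and with $\varepsilon_j\ge\delta$. The product of the two parts with $\varepsilon_j<\delta$ has norm $O(\delta)$. In each other term, anticommute a part with $\varepsilon_j\ge\delta$ next to $\Psi$ and use Parseval's identity.

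Let $\mathcal D=\int\|D(z)\Psi\|^2dz$. Since $D^*D=(\nu_\downarrow-c_3^*c_3)(\nu_\uparrow-c_4^*c_4)$, (11) gives
$$\mathcal D=V\nu_\uparrow\nu_\downarrow-\nu_\downarrow\mathcal N_4-\nu_\uparrow\mathcal N_3+O(Y)=Vn_\uparrow n_\downarrow+O(Y).\tag{12}$$
The second equality uses $\mathcal N_4=(\nu_\uparrow-n_\uparrow)V+\mathcal N_1$, the analogous identity for $\mathcal N_3$, and $\nu_\sigma-n_\sigma=O(\delta)$.

## 3. Two tools

**Lemma 3.** Let $X(z)=A_1(z)A_2(z)A_3(z)$, where each $A_i(z)$ is $c_{j_i}[g_i](z)$ or its adjoint, and $|g_i|\le1$. Let $b=\max_{i\ne l}\|g_i\|_2\|g_l\|_2$. Then
$$\Big\|\int\theta(z)X(z)\,dz\Big\|\le Cb\,\|\theta\|_{L^2}.$$

Translated fields are covered, since a translation multiplies $g_i$ by a phase.

*Proof.* Call the operator $Z$. Then $\|Z\|^2\le\|Z^*Z+ZZ^*\|$.

In $X(z)^*X(z')$, anticommute the three factors at $z'$ to the left. Each anticommutator that arises is a scalar of the form
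$$\kappa(z-z')=V^{-1}\sum_k\hat\kappa(k)e^{ik(z-z')},\qquad|\hat\kappa|\le1,\qquad V^{-1}\sum_k|\hat\kappa(k)|\le\|g_i\|_2\|g_l\|_2,$$
where $i,l$ label the two factors involved. The term without any anticommutator is $-X(z')X(z)^*$. Thus $\{X(z)^*,X(z')\}$ is a sum of boundedly many terms
$$\pm(\kappa_1\cdots\kappa_n)(z-z')\,U(z')W(z),\qquad1\le n\le3,$$
where $U$ and $W$ are the products of the remaining fields.

Convolution with $\kappa_1\cdots\kappa_n$ has norm at most $\prod_{s\ge2}V^{-1}\sum_k|\hat\kappa_s(k)|$ on Fock-space-valued $L^2$. So each term contributes at most $\|\theta\|_{L^2}^2$ times the norms of the four fields not involved in $\kappa_1$. Two of these fields come from each copy of $X$, so the product of their norms is at most $b^2$. ∎

For lattice momenta $q$ with $|q|\le3$, and for $|\xi|\le1$, define
$$J_t(q,\xi)=\frac1V\sum_{k_1+k_2=q}\hat m(p)\,e^{ip\xi}\,e^{-t(\lambda_1+\lambda_2+\delta/2)}.$$
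Let $\eta(t)=t^{-1/2}$ for $t\le1$, and $\eta(t)=t^{-3/2}+t^{-1}e^{-\delta t/2}$ for $t>1$.

**Lemma 4.** $|J_t(q,\xi)-m_t(\xi)|\le Ca\,\eta(t)$.

*Proof.* For $t>1$, use $|J_t|\le8\pi a\,e^{-\delta t/2}\gamma_1(t)$ and (3).

For $t\le1$, write $\lambda_1+\lambda_2+\delta/2=2p^2+\vartheta$, where $\vartheta=q^2/2-\mu_\uparrow-\mu_\downarrow-\delta/2=O(1)$. Dropping the restrictions $k_1\notin P_\uparrow$ and $k_2\notin P_\downarrow$ changes $J_t$ by $O(a)$. By Poisson summation, the unrestricted sum equals
$$e^{-t\vartheta}\sum_{n\in\mathbb Z^3}e^{iq\cdot nL/2}\,m_t(\xi+nL).$$
The terms with $n\ne0$ sum to $O(a)$ by Gaussian decay. Finally, $|e^{-t\vartheta}-1|\,m_t\le Cat^{-1/2}$. ∎

Integrate Lemma 4 against $dm(\xi)$. With
$$K_t(q)=\frac1V\sum_{k_1+k_2=q}\hat m(p)^2e^{-t(\lambda_1+\lambda_2+\delta/2)},\qquad\beta_t=\int m_t\,dm,$$
we obtain
$$|K_t(q)-\beta_t|\le Ca^2\eta(t),\qquad0\le\beta_t\le Ca^2t^{-3/2},\qquad\int_0^\infty\beta_t\,dt=\beta.\tag{13}$$
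Since $a\le\delta$, it follows that
$$\int_0^\infty\sup_{|q|\le3}K_t(q)\,dt\le\beta+Ca^2\log(1/\delta)\le Ca.\tag{14}$$
The restriction $|q|\le3$ is harmless, because $|k_3+k_4|\le3$ always holds.

## 4. Proof of Proposition 2

### 4.1. Normal ordering

For weights $h_j(k)\ge0$, let $G_h=\sum_{j,k}h_j(k)\|T_{j,k}\Psi\|^2$. We need the weights $h=1$ and $h=\varepsilon$.

**Lemma 5.**
$$G_1\le Ca^2V+Ca^2\log^2(1/\delta)\,\mathcal N,\qquad G_\varepsilon=\beta\mathcal D-a^2\mathcal FV+O(aY).$$

*Proof.* The three creation operators in $T_{j,k}$ belong to different species. Hence
$$T_{j,k}^*T_{j,k}=V^{-2}\sum_{\mathbf k,\mathbf k':\ k_j=k'_j=k}\phi(\mathbf k)\phi(\mathbf k')\prod_{i\ne j}\big(\mathbf 1(k_i=k_i')-c_{i,k_i}^*c_{i,k_i'}\big).$$
Expand the product, and let $I$ consist of $j$ and the indices for which the indicator is chosen. With $h_I=\sum_{j\in I}h_j(k_j)$, this gives
$$G_h=\sum_{\emptyset\ne I\subset\{1,2,3,4\}}(-1)^{|I|}\,|\phi|_{h,I}^2,\tag{15}$$
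where
$$|\phi|_{h,I}^2=V^{-2}\sum_{(k_j)_{j\in I}}h_I\,\Big\|\sum_{(k_i)_{i\notin I}}\phi(\mathbf k)\prod_{i\notin I}c_{i,k_i}\Psi\Big\|^2.$$
Each $|\cdot|_{h,I}$ is a seminorm on amplitudes.

*Step 1: a general bound.* Put $\phi_{t,\xi}=e^{-ip\xi}\prod_je^{-t\lambda_j(k_j)}$. Minkowski's inequality gives
$$|\phi|_{h,I}\le8\pi a\int_0^\infty e^{-\delta t/2}\sup_\xi|\phi_{t,\xi}|_{h,I}\,dt.\tag{16}$$
Suppose $|I|\le3$. Choose any $j_0\in I$ and $i_0\notin I$, and let $l,l'$ be the other two indices. We claim that
$$|\phi_{t,\xi}|_{h,I}^2\le\sup\big(h_Ie^{-t\lambda_I}\big)\,\gamma_l(t)\gamma_{l'}(t)\,\mathcal N,\tag{17}$$
where $\lambda_I=\sum_{j\in I}\lambda_j(k_j)$.

Indeed, $\phi_{t,\xi}=\prod_jg_j(k_j)$ with $|g_j|=e^{-t\lambda_j}$. After extracting $\prod_{j\in I}g_j$, the vector inside the norm depends only on $q=\sum_{j\in I}k_j$. At fixed $q$, the sum of $h_Ie^{-2t\lambda_I}$ is at most
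$$\sup\big(h_Ie^{-t\lambda_I}\big)\,V^{|I|-1}\prod_{j\in I\setminus\{j_0\}}\gamma_j(t).$$
By Parseval's identity, the sum over $q$ of the squared norms of the vectors is
$$V^{3-|I|}\int\Big\|\prod_{i\notin I}c_i[g_i](z)\Psi\Big\|^2dz\le V^{3-|I|}\,\mathcal N_{i_0}\prod_{i\notin I,\ i\ne i_0}\gamma_i(t).$$
This proves (17).

*Step 2: the weight $h=1$.* We can always arrange that $1\in\{j_0,i_0\}$. Then $\gamma_l\gamma_{l'}\le C\min(t^{-3/2},t^{-2})$ by (5). So (16) gives $|\phi|_{1,I}\le Ca\log(1/\delta)\,\mathcal N^{1/2}$ for $|I|\le3$. The term with $|I|=4$ is
$$4V^{-2}\sum_{\mathbf k}\frac{\hat m(p)^2}{E^2}\le Ca^2V\int_0^\infty t\,\gamma_2\gamma_3\gamma_4\,dt\le Ca^2V.$$
This proves the bound on $G_1$. From now on $h=\varepsilon$.

*Step 3: $I\not\supset\{1,2\}$.* If $I$ contains exactly one of $1,2$, take $\{j_0,i_0\}=\{1,2\}$. By (4) and (5), the right side of (17) is at most $Ct^{-1}(1+t)^{-2}\mathcal N$.

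If $I\subset\{3,4\}$, then $\varepsilon_I\le2$. Taking $i_0=1$, the right side of (17) is at most $C(1+t)^{-1}\min(t^{-3/2},t^{-2})\mathcal N$.

In both cases the square root is integrable in $t$. Hence $|\phi|_{\varepsilon,I}^2\le Ca^2\mathcal N\le CaY$.

*Step 4: $I=\{1,2\}$.* Write the two factors $1/E$ as integrals over $t$ and $s$. At fixed $q=k_1+k_2$, with $\tau=t+s$,
$$\frac1V\sum_{k_1+k_2=q}(\varepsilon_1+\varepsilon_2)\,\hat m(p)^2e^{-\tau(\lambda_1+\lambda_2+\delta/2)}\le\frac C\tau K_{\tau/2}(q).$$
Apply the Cauchy–Schwarz inequality in $q$, then Parseval's identity and (11). By (14),
$$|\phi|_{\varepsilon,I}^2\le CY\int_0^\infty\!\!\int_0^\infty\frac{\sup_qK_{(t+s)/2}(q)}{t+s}\,dt\,ds\le CaY.$$

*Step 5: $I=\{1,2,3\}$ and $I=\{1,2,4\}$.* In the first case, $|\phi|^2_{\varepsilon,I}=\sum_{k_4}\Sigma(k_4)\|c_{4,k_4}\Psi\|^2$, where
$$\Sigma(k_4)=\frac1{V^2}\sum_{k_1,k_2,k_3}\hat m(p)^2\,\frac{E-\varepsilon_4}{E^2}=\frac1V\sum_{k_3}\int_0^\infty(1-t\varepsilon_4)e^{-t(\lambda_3+\lambda_4)}K_t(-k_3-k_4)\,dt.$$
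Replacing $K_t$ by $\beta_t$ costs at most $Ca^2\int\eta\gamma_3\,dt\le Ca^2$. Then replacing $(1-t\varepsilon_4)e^{-t(\lambda_3+\lambda_4)}$ by $1$ costs at most $C\int\min(t,1)\beta_t\,dt\le Ca^2$.

Thus $\Sigma=\beta\nu_\downarrow+O(a^2)$, and the term equals $\beta\nu_\downarrow\mathcal N_4+O(aY)$. In the same way, $I=\{1,2,4\}$ gives $\beta\nu_\uparrow\mathcal N_3+O(aY)$.

*Step 6: $I=\{1,2,3,4\}$.* This term does not depend on $\Psi$:
$$\frac1V|\phi|^2_{\varepsilon,I}=\int_0^\infty\frac1{V^2}\sum_{k_3,k_4}e^{-t(\lambda_3+\lambda_4)}K_t(-k_3-k_4)\,dt.$$
For each $t>0$ the integrand is a convergent Riemann sum. By (13) it has an integrable majorant independent of $L$. Using (2), we see that $\beta\nu_\uparrow\nu_\downarrow-V^{-1}|\phi|^2_{\varepsilon,I}$ converges, as $L\to\infty$, to
$$\frac1{(2\pi)^9}\int_{P_\downarrow}dk_3\int_{P_\uparrow}dk_4\int dp\;\hat m(p)^2\left(\frac1{2p^2}-\frac{\mathbf 1(k_1\notin P_\uparrow,\ k_2\notin P_\downarrow)}E\right).\tag{18}$$
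If we replace $\hat m$ by $8\pi a$ and $\delta$ by $0$, then (18) becomes $a^2\mathcal F$. The formula $E=\sum_j\varepsilon_j$ does not involve $\delta$, so only the domains depend on $\delta$. We estimate the two replacements in two regions.

For $|p|>5$, the indicator equals $1$ and $E=2p^2+O(1)$. So the bracket is $O(|p|^{-4})$. Replacing $\hat m$ costs at most
$$Ca^2\int_{|p|>5}\min(1,R^2p^2)\,|p|^{-4}dp\le Ca^2R.$$
Setting $\delta=0$ changes the $(k_3,k_4)$-domain by a set of volume $O(\delta)$, and so costs $O(a^2\delta)$.

For $|p|\le5$, all four momenta are bounded, and any three of them can serve as integration variables. On the domain for $\delta$, and also on the domain for $\delta=0$, we have $E\ge\frac14\sum_j|k_j^2-\mu_j|$. Thus, for any $i\ne l$,
$$E^{-1}\le C\,|k_i^2-\mu_i|^{-1/2}\,|k_l^2-\mu_l|^{-1/2}.$$
Each factor is locally integrable, uniformly in $\mu_i,\mu_l\in[0,1]$. So the absolute value of the bracket has integral $O(1)$, and replacing $\hat m$ costs $O(a^2R^2)$.

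On the symmetric difference of the two domains, some $k_j$ lies in the shell $\mu_j<k_j^2\le\mu_j+\delta$, which has volume $O(\delta)$. Choosing $i,l\ne j$ shows that setting $\delta=0$ costs $O(a^2\delta)$ in the $1/E$ term. The same bound is immediate for the $1/(2p^2)$ term.

Hence $|\phi|^2_{\varepsilon,I}=V\big(\beta\nu_\uparrow\nu_\downarrow-a^2\mathcal F+O(a^2\delta)\big)$, and $a^2\delta V\le aY$. Inserting Steps 3–6 into (15) and using the first equality in (12) proves the lemma. ∎

### 4.2. The mixed terms

**Lemma 6.** Uniformly in $\xi$, the quantity $Q=\int\langle c_3(y)^*c_1(x)\Psi,D(z)\Psi\rangle\,dz$ satisfies
$$|Q|\le C(\delta^{-1}S_1+Y).$$
The same holds with $c_2(y)c_4(x)^*$ in place of $c_3(y)^*c_1(x)$.

*Proof.* The second statement follows from the first by exchanging the spins.

We have $\int c_1(x)^*c_4(z)^*dz=0$, because the two species have disjoint momenta. Normal ordering therefore gives
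$$Q=\int\langle\Psi,c_1(x)^*c_3(z)^*c_4(z)^*c_3(y)\Psi\rangle\,dz.$$
By momentum conservation, only $|k_1|\le5$ contributes. For the momenta of the three creation operators, insert
$$1=\int_0^\infty(\varepsilon_1+\varepsilon_3+\varepsilon_4)\,e^{-t(\lambda_1+\lambda_3+\lambda_4)}\,dt,$$
which holds because $\lambda_1+\lambda_3+\lambda_4=\varepsilon_1+\varepsilon_3+\varepsilon_4>0$.

Let $g_1^t(k)=\mathbf 1(|k|\le5)\,e^{ik\xi/2}e^{-t\lambda_1(k)}$, and let $g_j^t=e^{-t\lambda_j}$ for $j=3,4$. Then
$$Q=\sum_{j\in\{1,3,4\}}\sum_k\varepsilon_j(k)\langle c_{j,k}\Psi,X_{j,k}\Psi\rangle,$$
where
$$X_{j,k}=\pm\int_0^\infty\!dt\;\overline{g_j^t(k)}\;V^{-1/2}\!\int e^{-ikz}X_j^t(z)\,dz,\qquad X_j^t(z)=\Big(\prod_{i\in\{1,3,4\}\setminus\{j\}}c_i[g_i^t](z)^*\Big)c_3(y).$$
By (5), the product of the two creation fields has norm at most $C(1+t)^{-1}$. Minkowski's inequality and Parseval's identity give
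$$\Big(\sum_k\varepsilon_j(k)\|X_{j,k}\Psi\|^2\Big)^{1/2}\le C\mathcal N^{1/2}\int_0^\infty\frac{dt}{t^{1/2}(1+t)}\le C\mathcal N^{1/2}.$$

Write $c_{j,k}=(c_{j,k}+T_{j,k})-T_{j,k}$. By Cauchy–Schwarz, the first part contributes at most $C(S_1\mathcal N)^{1/2}$ to $Q$.

For the second part, compute $T_{j,k}$ from (7), with integration variables $s,\xi',z'$. Then $\sum_k\varepsilon_j(k)\langle T_{j,k}\Psi,X_{j,k}\Psi\rangle$ is the integral, against $e^{-\delta s/2}\,ds\,dt\,dm(\xi')$, of
$$\pm\int dz'\,\Big\langle W(z')\Psi,\ c_2^s(z'-\xi'/2)\int\theta(z'-z)X_j^t(z)\,dz\ \Psi\Big\rangle.$$
Here $W(z')$ is a product of translates of the two fields $c_i^s(z')^*$ with $i\in\{1,3,4\}\setminus\{j\}$. The function $\theta$ has Fourier coefficients bounded in modulus by $\mathbf 1(|k|\le5)\,\varepsilon_je^{-(t+s)\lambda_j}$. By (4) and (5),
$$\|W\|\le C\min(s^{-3/4},s^{-1}),\qquad\|\theta\|_{L^2}\le C(1+t+s)^{-3/2}.$$

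The operator $X_j^t$ contains no field of species 2. We can therefore anticommute $c_2^s$ past it, so that $c_2^s$ acts on $\Psi$. Lemma 3, with $b\le C$, bounds the $z$-integral in operator norm. After Cauchy–Schwarz in $z'$, the second part is at most
$$Ca(V\mathcal N_2)^{1/2}\int_0^\infty\!\!\int_0^\infty\frac{\min(s^{-3/4},s^{-1})}{(1+t+s)^{3/2}}\,dt\,ds\le Ca(V\mathcal N_2)^{1/2}.$$
Altogether $|Q|\le C(\delta^{-1}S_1+\delta\mathcal N+a^2V+\mathcal N_2)$, and (10) finishes the proof. ∎

### 4.3. Conclusion of the proof

Writing $c=(c+T)-T$ and using Lemma 5 and (10), we get
$$\mathcal N_>\le2\delta^{-1}S_1+2G_1\le2\delta^{-1}S_1+Ca^2V+Ca^2\log^2(1/\delta)\,(\mathcal N_>+\delta V).$$
Since $a\le\delta\le\delta_0$, this gives (8) if $\delta_0$ is small. In particular, $Y\le C\delta^{-1}S_1+C\delta^2V$.

The kinetic energy of $\Psi$ is exactly
$$\sum_\sigma\Big(\mu_\sigma N_\sigma-\sum_k(\mu_\sigma-k^2)_+\Big)+S_0+\sum_{j,k}\varepsilon_j(k)\|c_{j,k}\Psi\|^2,\tag{19}$$
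and $V^{-1}\sum_k(\mu_\sigma-k^2)_+\to\frac25\mu_\sigma\rho_\sigma$. Expanding the square in $S_2$ and using (2), the interaction energy is exactly
$$S_2-(8\pi a-\beta)\mathcal D+2\operatorname{Re}\int dm(\xi)\int dz\,\langle\psi_\downarrow(y)\psi_\uparrow(x)\Psi,D(z)\Psi\rangle.$$
In the last term insert
$$\psi_\downarrow(y)\psi_\uparrow(x)=c_3(y)^*c_4(x)^*+c_3(y)^*c_1(x)+c_2(y)c_4(x)^*+c_2(y)c_1(x).\tag{20}$$
The four terms contribute as follows.

- Since $m$ is even, Taylor expansion gives $\int c_3(y)^*c_4(x)^*dm(\xi)=8\pi aD(z)+O(aR^2)$ in operator norm. So the first term contributes $16\pi a\mathcal D+O(aR^2V)$.
- The two mixed terms contribute $O(a\delta^{-1}S_1+aY)$, by Lemma 6.
- For the last term, the identity $E\phi=\hat m$ gives $\int dm(\xi)\int dz\,c_1(x)^*c_2(y)^*D(z)=\sum_{j,k}\varepsilon_j(k)c_{j,k}^*T_{j,k}$. Its contribution and the last sum in (19) therefore add up to $S_1-G_\varepsilon$.

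Thus
$$\begin{aligned}\langle\Psi,H_u^{\uparrow\downarrow}\Psi\rangle={}&V\sum_\sigma\mu_\sigma\big(n_\sigma-\tfrac25\rho_\sigma\big)+S_0+S_1+S_2\\&+(8\pi a+\beta)\mathcal D-G_\varepsilon+O(a\delta^{-1}S_1+aY).\end{aligned}$$
By Lemma 5 and (12),
$$(8\pi a+\beta)\mathcal D-G_\varepsilon=V\big(8\pi an_\uparrow n_\downarrow+a^2\mathcal F\big)+O(aY).$$
Together with the bound on $Y$, this proves (9). ∎

## 5. The lower bound

Suppose first that $v$ is bounded. Dropping the interaction between equal spins gives $H_v\ge H_v^{\uparrow\downarrow}$.

Take $\delta=C_0R$, where $C_0\ge1$ is at least the constant in (9). This is allowed if $R$ is small. The error $Ca\delta^{-1}S_1$ is then at most $S_1$. Since $S_0,S_2\ge0$, every normalized $\Psi$ satisfies
$$\langle\Psi,H_v\Psi\rangle\ge(\mathcal E-CaR^2)V.$$
In the thermodynamic limit $\mathcal E\to e_{\rm HY}$, which gives the lower bound.

For general $v$, apply this to $v_n=\min(v,n)\le v$. The constants do not depend on $n$, so it suffices to show that the scattering lengths $a_n$ converge to $a$. Recall from [LY, Appendix A] that
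$$\min\Big\{\int_{|x|<\ell}\Big(|\nabla f|^2+\tfrac12v|f|^2\Big):\ f\in H^1,\ f=1\text{ on }|x|=\ell\Big\}=\frac{4\pi a\ell}{\ell-a}.\tag{21}$$
This shows that $a_n$ is nondecreasing and at most $a$. The minimizers for $v_n$ are bounded in $H^1$, so a subsequence converges weakly and almost everywhere. Use the limit as a trial function in (21). Weak lower semicontinuity and Fatou's lemma give $a\le\lim a_n$. ∎

## 6. The upper bound

### 6.1. A trial state for the potential $w$

Take $u=w$ and $\delta=R$. Let $N_\sigma=\lceil(\rho_\sigma+MR^3)V\rceil$, where the universal constant $M\ge1$ will be chosen at the end. Constants $C$ do not depend on $M$.

The shell $\mu_\sigma<k^2\le\mu_\sigma+\delta$ contains asymptotically at least $\delta^{3/2}V/(6\pi^2)$ modes. So, for $R$ small depending on $M$, there is a Slater determinant $\Omega$ of plane waves with these particle numbers which fills $\{k^2\le\mu_\sigma\}$ and has all its momenta in $P_\sigma$. It satisfies $c_{j,k}\Omega=0$ whenever $\varepsilon_j(k)>0$. Define
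$$\Phi=\frac{e^{-B}\Omega}{\|e^{-B}\Omega\|}.$$
The exponential series terminates, so $\Phi\in H^1$. The denominator is nonzero because $\langle\Omega,e^{-B}\Omega\rangle=1$.

Since $T_{j,k}$ commutes with $B$, we have $(c_{j,k}+T_{j,k})e^{-B}=e^{-B}c_{j,k}$. Hence
$$(c_{j,k}+T_{j,k})\Phi=0\qquad\text{whenever }\varepsilon_j(k)>0.\tag{22}$$
So $S_1=0$ in the state $\Phi$, and (8) gives
$$\mathcal N_1+\mathcal N_2\le Ca^2V.\tag{23}$$
Also $S_0\le CMR^3V$, because $B$ never adds a particle to $P_\sigma$.

**Lemma 7.** For almost every $\xi$ with $|\xi|\le6R$,
$$\int\big\|\big(\psi_\downarrow(y)\psi_\uparrow(x)-(1-\omega(\xi))D(z)\big)\Phi\big\|^2dz\le CR^2V,$$
$$\int\|\psi_\sigma(y)\psi_\sigma(x)\Phi\|^2dz\le CR^2V.$$

*Proof.* Let $T_1(x)=V^{-1/2}\sum_ke^{ikx}T_{1,k}$. We first show that
$$\|T_1(x)\|\le Ca.\tag{24}$$
By (7), with $\theta_t(x)=V^{-1}\sum_{k\notin P_\uparrow}e^{ikx-t\lambda_1(k)}$,
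$$T_1(x)=\int_0^\infty\!dt\,e^{-\delta t/2}\!\int\! dm(\xi')\!\int\! dz'\;\theta_t(x-z'-\xi'/2)\,c_2^t(z'-\xi'/2)^*D_t(z').$$

For $t\ge1$, apply Lemma 3 with $\|\theta_t\|_{L^2}\le Ct^{-1/2}$ and $b\le Ct^{-1}$. It bounds the $z'$-integral by $Ct^{-3/2}$.

For $t\le1$, the function $\theta_t$ is a bounded multiple of the periodic heat kernel, minus a function of $L^2$-norm $O(1)$ coming from the modes in $P_\uparrow$. The heat kernel has $L^1$-norm one, so its contribution is at most $Ct^{-3/4}$ by the triangle inequality. Lemma 3 gives the same bound for the other part. Integrating over $t$ and $\xi'$ proves (24).

Now write $\approx$ for equality up to a vector-valued function of $z$ whose $L^2(dz)$-norm is at most $CR\sqrt V$. Apply (20) to $\Phi$. Since $c_3,c_4$ have bounded derivatives, $c_3(y)^*c_4(x)^*\Phi\approx D(z)\Phi$. The two mixed terms are $\approx0$ by (23).

For the last term, (22) gives
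$$c_2(y)c_1(x)\Phi=T_1(x)c_2(y)\Phi-\{c_2(y),T_1(x)\}\Phi.$$
The first summand is $\approx0$ by (23) and (24). Directly from the definitions,
$$\{c_2(y),T_1(x)\}\Phi=\int_0^\infty J_t(-i\nabla_z,\xi)\,D_t(z)\Phi\,dt.$$
This is an identity in $L^2(dx\,dy)$, with the integral improper at $t=0$.

By Parseval's identity, Lemma 4 and (6), replacing $J_t$ by $m_t(\xi)$ costs at most
$$Ca\sqrt V\int_0^\infty\frac{\eta(t)}{1+t}\,dt\le Ca\sqrt V.$$
By (3) and (6), replacing $D_t$ by $D$ then costs at most
$$Ca\sqrt V\int_0^\infty t^{-3/2}\min(t,1)\,dt\le Ca\sqrt V.$$
Since $\int m_t\,dt=\omega$, we obtain $c_2(y)c_1(x)\Phi\approx-\omega(\xi)D(z)\Phi$. This proves the first bound.

For the second bound, take $\sigma=\uparrow$; the other case is symmetric. Since $(c_4(x)^*)^2=0$, we have $\|c_4(y)^*c_4(x)^*\|\le C|\xi|$. The mixed terms are $\approx0$ by (23). Finally, $T_1$ contains no field of species 1, so
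$$c_1(y)c_1(x)\Phi=T_1(x)c_1(y)\Phi\approx0.\qquad∎$$

Because $\Phi\in H^1$ and $\omega$ is Lipschitz, the average of the first integral in Lemma 7 over the sphere $|\xi|=r$ is continuous in $r>0$. The bound therefore holds for the average over $|\xi|=\ell$. As $w$ has mass at most $16\pi a$, we get $S_2\le CaR^2V$.

Let $\Pi_=$ and $\Pi_{\ne}$ denote the expected numbers of equal-spin and opposite-spin pairs at distance at most $3\ell=6R$. By (9) and Lemma 7,
$$\langle\Phi,H_w^{\uparrow\downarrow}\Phi\rangle\le(e_{\rm HY}+CMR^3)V,\qquad\Pi_=\le CR^5V,\qquad\Pi_{\ne}\le CR^3V.\tag{25}$$
These three quantities are continuous on $H^1$. We may therefore replace $\Phi$ by a smooth normalized function with the same particle numbers that still satisfies (25).

### 6.2. Inserting the hard core

An *ensemble* is a family of wave functions $\Phi_\alpha$, each with definite particle numbers, such that $\int\|\Phi_\alpha\|^2d\alpha=1$. Its mean energy is $\int\langle\Phi_\alpha,H\Phi_\alpha\rangle\,d\alpha$. Its mean particle numbers $\bar N_\sigma$ are defined in the same way.

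**Lemma 8.** Let $v$ be as in Theorem 1. Let $\Phi$ be smooth and normalized, with particle numbers $N_\sigma$. Then there is an ensemble whose members have at most $N_\sigma$ particles of spin $\sigma$, such that
$$\bar N_\sigma\ge N_\sigma-2\Pi_=-\Pi_{\ne},$$
and whose mean $H_v$-energy is at most
$$\langle\Phi,H_w^{\uparrow\downarrow}\Phi\rangle+CR^{-2}\Pi_=.$$

*Proof.* *The deletion procedure.* Let $0\le g_{ij}\le1$ be even $H^1$ functions of $z_i-z_j$, whose form depends only on whether $i$ and $j$ have equal spins. Put $F_i=\prod_{j\ne i}g_{ij}$. For each graph $G$ on the particle labels, define
$$\Phi_G=\Phi\prod_{\{i,j\}\in G}(1-g_{ij}^2)^{1/2}\prod_{\{i,j\}\notin G}g_{ij}.$$
Then $\sum_G|\Phi_G|^2=|\Phi|^2$ pointwise.

Keep the particles that are isolated vertices of $G$. Regard $G$, together with the positions of all other particles, as the index $\alpha$. As a function of the kept particles, $\Phi_G$ is in $H^1$. It is antisymmetric within each spin, because the factor multiplying $\Phi$ is symmetric in the kept particles of each spin. So we obtain an ensemble. It has two properties.

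(a) The positions of all particles, kept or not, have law $|\Phi|^2$. Given the positions, particle $i$ is kept with probability $F_i^2\ge1-\sum_{j\ne i}(1-g_{ij}^2)$. In particular, deletion does not increase the mean of any nonnegative pair interaction.

(b) The mean kinetic energy equals $\sum_i\|\nabla_i(F_i\Phi)\|^2$.

To see (b), note that if $i$ is isolated in $G$, then $\Phi_G$ is $F_i\Phi$ times a factor independent of $z_i$. The squares of these factors sum to one over the graphs on the other labels.

We apply the procedure twice.

*First deletion: equal spins.* Let $0\le g\le1$ be smooth and radial, with $g=0$ on $|x|\le2\ell$, $g=1$ on $|x|\ge3\ell$, and $|\nabla g|^2+|\Delta g|\le C\ell^{-2}$. Take $g_{ij}=g(z_i-z_j)$ for equal spins, and $g_{ij}=1$ otherwise. Integration by parts gives
$$\|\nabla_i(F_i\Phi)\|^2=\int F_i^2|\nabla_i\Phi|^2-\int F_i(\Delta_iF_i)|\Phi|^2.$$
Where $F_i>0$, we have
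$$-F_i\Delta_iF_i\le-F_i^2\Delta_i\log F_i=\sum_{j\ne i}\frac{F_i^2}{g_{ij}^2}\big(|\nabla g_{ij}|^2-g_{ij}\Delta g_{ij}\big)\le\sum_{j\ne i}\big(|\nabla g_{ij}|^2+|\Delta g_{ij}|\big).$$
Where $F_i=0$, the left side vanishes.

By (a) and (b), the mean $H_w^{\uparrow\downarrow}$-energy increases by at most $CR^{-2}\Pi_=$. On average at most $2\Pi_=$ particles are lost, and the mean of $\Pi_{\ne}$ does not increase. Every member $\varphi$ of the new ensemble is smooth, and vanishes whenever two particles of equal spin are within distance $2\ell$.

*Second deletion: opposite spins.* Let $f$ be the minimizer in (21), extended by $1$. By [LY, Appendix A], $f$ is radial, $0\le f\le1$, and $f=(1-a/|x|)/(1-a/\ell)$ for $R\le|x|\le\ell$. For every smooth real $\chi$,
$$\int_{|x|<\ell}\Big(\nabla f\cdot\nabla(f\chi)+\tfrac12vf^2\chi\Big)=\tfrac12\int\chi\,dw.$$
If $\chi$ vanishes near $|x|=\ell$, this is the first variation of (21) along $f(1+s\chi)$. If $\chi$ is supported in $|x|>R$, it is Green's formula, since $f'(\ell)=a/(\ell(\ell-a))$. A partition of unity gives the general case.

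Take $\chi=|\zeta|^2$ with $\zeta$ smooth, and use $|\nabla(f\zeta)|^2=f^2|\nabla\zeta|^2+\nabla f\cdot\nabla(f|\zeta|^2)$. This gives
$$\int_{|x|<\ell}\Big(|\nabla(f\zeta)|^2+\tfrac12vf^2|\zeta|^2\Big)\le\int_{|x|<\ell}|\nabla\zeta|^2+\tfrac12\int|\zeta|^2dw.\tag{26}$$

Apply the deletion procedure to each $\varphi$, with $g_{ij}=f(z_i-z_j)$ for opposite spins and $g_{ij}=1$ otherwise. Equal spins do not interact on the support of $\varphi$. A pair $i,j$ is kept with probability at most $\frac12(F_i^2+F_j^2)$. So the resulting $H_v$-energy is at most
$$\sum_i\int\Big(|\nabla_i(F_i\varphi)|^2+\frac12\sum_{j\text{ of spin opposite to }i}v(z_i-z_j)\,F_i^2|\varphi|^2\Big).\tag{27}$$

Fix $i$ and all coordinates other than $z_i$. Either $\varphi$ vanishes for all $z_i$, or the balls of radius $\ell$ around the particles of opposite spin are disjoint. In the second case, $F_i=f(z_i-z_j)$ in the ball around $z_j$, and $F_i=1$ outside all the balls. Apply (26) in each ball and sum over $i$. Each opposite-spin pair appears twice with weight $w/2$, so (27) is at most $\langle\varphi,H_w^{\uparrow\downarrow}\varphi\rangle$.

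By (a), the second deletion loses on average at most $\Pi_{\ne}$ particles of each spin. ∎

### 6.3. The thermodynamic limit

Apply Lemma 8 to the state in (25). The mean loss of particles is at most $C_1R^3V$, with $C_1$ independent of $M$. Fix $M=C_1+1$. We obtain an ensemble on the torus with
$$\bar N_\sigma\ge(\rho_\sigma+R^3)V,\qquad\text{mean energy}\le(e_{\rm HY}+CR^3)V.$$

It remains to use the standard box argument ([Ro]; see also [La, §5.4]). Put $d=\sqrt L$ and $L'=L+2d+R$. Choose a smooth function $h$, supported in a cube of side $L+2d$, with $\sum_{n\in\mathbb Z^3}h(x+nL)^2=1$ and $|\nabla h|\le C/d$.

Multiplying a periodic wave function by $\prod_ih(z_i)$ preserves its norm. It produces a Dirichlet wave function in the larger cube, and raises the energy by at most $Cd^{-2}$ per particle. Tile space with copies of this state, separated by corridors of width $R$. This shows that every normalized periodic $\Psi$ with particle numbers $N'_\sigma\le N_\sigma$ satisfies
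$$L'^3\,e\big(N'_\uparrow/L'^3,\,N'_\downarrow/L'^3\big)\le\langle\Psi,H_v\Psi\rangle+CV/L.$$

Average this inequality over the ensemble and use the convexity of $e$. For large $L$ we have $\bar N_\sigma/L'^3\ge\rho_\sigma$, so monotonicity gives
$$e(\rho_\uparrow,\rho_\downarrow)\le e\big(\bar N_\uparrow/L'^3,\,\bar N_\downarrow/L'^3\big)\le\frac V{L'^3}\Big(e_{\rm HY}+CR^3+\frac CL\Big).$$
Letting $L\to\infty$ and undoing the rescaling completes the proof of Theorem 1. ∎
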